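\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{question}{Question}

\begin{document}

\title{The exact degree condition in Llarull's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\"ar and Zeidler showed that surjectivity cannot replace nonzero degree in Llarull's theorem if $n\ge3$. We determine what can. Let $M$ be a closed manifold of dimension $m\ge n\ge3$ admitting positive scalar curvature. For each homotopy class of maps $M\to\S^n$, either Llarull's rigidity theorem holds with its sharp constant, or the class contains arbitrarily contracting surjections for metrics of arbitrarily large scalar curvature. A bordism-valued degree decides between the two cases. Nothing is assumed about orientability, spin structures or the fundamental group. For $m=n$ we also show that surjectivity does suffice if $\vol(M)\le2\vol(\S^n)$, and that the factor $2$ is optimal.
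\end{abstract}

\maketitle

\section{Introduction}

Let $\S^n=(S^n,\gamma)$ be the unit sphere. The following theorem is due to Llarull \cite{Ll98} for spin manifolds and to Wang, Wang, Xie and Zhu \cite{WWXZ} in general.

\begin{theorem*}[Llarull; Wang--Wang--Xie--Zhu]
Let $M$ be a closed connected oriented Riemannian $n$-manifold with $\scal\ge n(n-1)$. Then every smooth $1$-Lipschitz map $M\to\S^n$ of nonzero degree is an isometry.
\end{theorem*}

The role of the degree has been studied from several sides:
\begin{itemize}[label=$\triangleright$,leftmargin=5mm]
\item B\"ar and Zeidler \cite{BZ} proved that surjectivity is enough if $n=2$ or $\Ric\ge n-1$, but not in general. If $M$ and $N$ are closed and connected of dimension $n\ge3$ and $M$ admits positive scalar curvature, they construct surjections $M\to N$ with arbitrarily small Lipschitz constant for metrics with arbitrarily large scalar curvature. These maps are null-homotopic.
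\item If $M$ is spin and $\dim M>n$, an index of the Dirac operator of the fiber can serve as the degree \cite{Ll96,GS,To}. Riedler and Tony \cite{RT} showed that $M$ is then a Riemannian product.
\item Minimal hypersurface methods apply to certain maps of nonzero degree onto the product of a sphere with a torus or an enlargeable manifold \cite{HSS,Ch,BiZ}.
\end{itemize}
The positive results in this list give sufficient conditions. Riedler and Tony, referring to a similar question of Gromov \cite{Gr23}, ask whether the index can be replaced by the absence of positive scalar curvature on the fibers. We look for a condition which is also necessary.

\begin{question}
In which homotopy classes of maps $M\to\S^n$ does Llarull's theorem hold, and in which does the flexibility found by B\"ar and Zeidler occur?
\end{question}

We will see that every homotopy class is of exactly one of these two kinds.

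Throughout, maps are smooth and $M$ is a closed connected manifold of dimension $m\ge n\ge3$, not necessarily orientable. Factor the stable normal bundle of $M$ as $M\to B\to BO$, where the first map is $2$-connected and the second is a fibration which is injective on $\pi_2$ and bijective on higher homotopy groups. A \emph{$B$-manifold} is a manifold with a lift of its stable normal bundle to $B$, and $\Omega_k(B)$ is the bordism group of closed $k$-dimensional $B$-manifolds.

A regular fiber $F$ of a map $f$ from a closed $m$-dimensional $B$-manifold to $S^n$ or to the torus $T^n$ is normally framed. Hence it defines a homotopy invariant
\[
\deg(f)=[F]\in\Omega_{m-n}(B).
\]
For $m=n$ this is the usual degree, taken modulo $2$ if $M$ is not orientable. We call $d\in\Omega_{m-n}(B)$ \emph{psc} if it is the degree of a map $X\to T^n$, where $X$ is a closed $m$-dimensional $B$-manifold admitting positive scalar curvature. For instance, $[F]$ is psc if $F$ or $F\times T^n$ admits positive scalar curvature, and $0$ is psc.

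\begin{theorem}\label{rigid}
Let $g$ be a metric on $M$ with $\scal_g\ge n(n-1)$ and let $f\colon (M,g)\to\S^n$ be a $1$-Lipschitz map whose degree is not psc.

Then $(M,g)$ is a Riemannian product $\S^n\times F$ with $F$ Ricci-flat, and $f$ is the projection.
\end{theorem}

Neither the degree condition nor the constant can be weakened, in any homotopy class.

\begin{theorem}\label{flexible}
Assume that $M$ admits positive scalar curvature and let $\cc$ be a homotopy class of maps $M\to S^n$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=8mm]
\item If $\deg(\cc)$ is psc, then for all $S_0,\eps>0$ there are a metric on $M$ with $\scal\ge S_0$ and a surjective $\eps$-Lipschitz map in $\cc$.
\item Whatever the degree, for each $\sigma<n(n-1)$ there are a metric on $M$ with $\scal>\sigma$ and a $1$-Lipschitz map in $\cc$.
\end{enumerate}
\end{theorem}

Call $\cc$ \emph{rigid} if the conclusion of Theorem~\ref{rigid} holds whenever $\scal_g\ge n(n-1)$ and $f\in\cc$ is $1$-Lipschitz. Call it \emph{flexible} if the conclusion of Theorem~\ref{flexible}(a) holds.

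\begin{corollary*}
Assume that $M$ admits positive scalar curvature. Then every homotopy class $\cc$ of maps $M\to S^n$ is either rigid or flexible. Let $F$ be a regular fiber of a map $f\in\cc$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=8mm]
\item If $m\le n+1$, then $\cc$ is rigid if and only if $f$ is not null-homotopic.
\item If $f$ is a submersion and $m\ge5$, then $\cc$ is rigid if and only if $F\times T^n$ does not admit positive scalar curvature.
\item If $M$ is simply connected and $m>n$, then $\cc$ is rigid if and only if $M$ is spin and $\alpha(F)\neq0$ in $KO_{m-n}$.
\end{enumerate}
\end{corollary*}

Part (b) answers the question of Riedler and Tony for the sphere, with $F\times T^n$ in place of $F$. For $m\le7$ a class is psc exactly if it is represented by a manifold of positive scalar curvature, see Lemma~\ref{low}. We do not prove this for larger $m$. Nor do we treat the target $\S^2$ or maps which are merely area non-increasing.

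Our last result locates the point at which surjectivity stops being sufficient.

\begin{theorem}\label{volume}
Let $M$ and $N$ be closed connected manifolds of dimension $n\ge3$, with $N$ Riemannian.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=8mm]
\item If $M$ admits positive scalar curvature, then for all $S_0,\eps>0$ there are a metric on $M$ with $\scal\ge S_0$ and $\vol(M)\le(2+\eps)\vol(N)$ and a surjective $1$-Lipschitz map $M\to N$.
\item If $M$ carries a metric with $\scal\ge n(n-1)$ and $\vol(M)\le2\vol(\S^n)$, then every surjective $1$-Lipschitz map $M\to\S^n$ is an isometry.
\end{enumerate}
\end{theorem}

After rescaling $N$, part (a) contains \cite[Theorem~2]{BZ}. By Bishop's inequality, part (b) contains the smooth $1$-Lipschitz case of \cite[Theorem~1]{BZ} for $n\ge3$.

The main step in the proof of Theorem~\ref{rigid} is to show that a violation of Llarull's inequality can be amplified indefinitely (Proposition~\ref{gap}). We do this by enlarging the metric along graphs of prescribed mean curvature. Such graphs in $M\times\R$ were used to deform weighted scalar curvature in \cite{O1,O2,WZ}. Here we twist $M\times\R$ by the Killing forms of the sphere and rotate the map at the same time, which is what produces the constant $n(n-1)$. The width theorem of \cite{O1} enters only in part (a) of the corollary and in Theorem~\ref{volume}(b), and only for $m\ge8$.

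\section{Proof of Theorem~\ref{rigid}}

By a measure on a closed Riemannian manifold $(X,g)$ we mean a smooth positive density $\mu=e^{-\phi}dV_g$. Following Perelman \cite{Pe}, put
\[
S(g,\mu)=\scal_g+2\Delta\phi-|d\phi|^2 .
\]
The lowest eigenvalue $\lambda(g)$ of $-4\Delta+\scal_g$ equals $\max_\mu\min_XS(g,\mu)$. If $\lambda(g)>0$ and $\dim X\ge3$, the conformal Laplacian is positive, so $X$ admits positive scalar curvature. The divergence $\Div_\mu Y=\Div_gY-Y\phi$ depends only on $\mu$. The norm of a $2$-form is $|\omega|^2=\sum_{i<j}\omega_{ij}^2$.

For exact $a$, the following lemma is a variant of the graph construction in \cite[Section~3]{O2}.

\begin{lemma}\label{graph}
Let $(X,g)$ be closed, with a measure $\mu$ and a $1$-form $a$. Let $h\colon(-\ell,\ell)\to\R$ be smooth and onto, with $h(0)=0$ and $h'\ge c>0$. For a function $u$ write
\[
\beta=a+du,\qquad W=\sqrt{1+|\beta|^2},\qquad Y=\beta^\sharp/W,\qquad \hat g=g+\beta^2 .
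\]
Then there is a smooth $u\colon X\to(-\ell,\ell)$ with $\Div_\mu Y=h(u)$. It satisfies
\begin{equation}\label{eq.graph}
S(\hat g,\mu)\ge S(g,\mu)-\tfrac12|da|^2+h(u)^2-2h'(u)\min\{|a|,\tfrac14|a|^2\}+|d\log W|_{\hat g}^2 .
\end{equation}
If $da=0$, then $W\le1+\max|a|+C/c$, where $C$ depends only on $g$ and $\mu$.
\end{lemma}

\begin{proof}
Give $X\times\R$ the metric $\bar g=g+(dt+a)^2$ and the weight $e^{-\phi}$. By O'Neill's formula its weighted scalar curvature is $\bar S=S(g,\mu)-\frac12|da|^2$. Put $\mathcal R=\Ric_{\bar g}+\bar\nabla^2\phi$.

For any $u$, the graphs $t=u+\mathrm{const}$ form a foliation with induced metric $\hat g$ and lapse $w=1/W$. Their unit normal $\nu$ is $w\partial_t$ minus the horizontal lift of $Y$. So the weighted mean curvature $H-\nu\phi$ equals $-q$, where $q=\Div_\mu Y$, and its normal derivative is $Yq$. Let $A$ be the second fundamental form and $\hat\Delta_\phi=\hat\Delta-\hat\nabla\phi\cdot\hat\nabla$. The variation formula for the mean curvature and the Gauss equation read
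\begin{align}
Yq&=-w^{-1}\hat\Delta_\phi w-|A|^2-\mathcal R(\nu,\nu),\label{eq.jacobi}\\
S(\hat g,e^{-\phi}dV_{\hat g})&=\bar S-2\mathcal R(\nu,\nu)+q^2-|A|^2 .\notag
\end{align}
Now $\mu=we^{-\phi}dV_{\hat g}$, and multiplying the measure by $w$ adds $-2w^{-1}\hat\Delta_\phi w+|d\log w|^2_{\hat g}$ to $S$. Therefore
\[
S(\hat g,\mu)=\bar S+q^2+2Yq+|A|^2+|d\log W|^2_{\hat g}.
\]
If $q=h(u)$, then $Yq=h'(u)\,du(Y)$. Since $du(Y)=(|\beta|^2-\langle a,\beta\rangle)/W$ is at least $-|a|$ and at least $-\frac14|a|^2$, we obtain \eqref{eq.graph}.

For existence, replace $a$ by $\tau a$ with $0\le\tau\le1$. For $\tau=0$ the function $u=0$ is a solution. The linearized equation is elliptic with zeroth order coefficient $-h'(u)<0$, hence invertible. Evaluating the equation at the extrema of $u$ bounds $|h(u)|$ independently of $\tau$. At a minimum of $w$, equation \eqref{eq.jacobi} gives $Yq\le\max|\mathcal R|$, while $du(Y)\ge W-1-|a|$. Thus
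\[
W\le1+\max|a|+\max|\mathcal R|/c .
\]
The equation is therefore uniformly elliptic along the family. The H\"older gradient estimate \cite[Theorem~13.1]{GT} and Schauder theory complete the continuity method. If $da=0$, then $\bar g$ is locally the product metric, so $\max|\mathcal R|$ does not depend on $a$.
\end{proof}

For a homotopy class $\cc$ of maps $M\to S^n$ define
\[
\Lambda(\cc)=\sup\{\lambda(g)\mid g\ge f^*\gamma\text{ for some }f\in\cc\}.
\]
Let $\alpha_1,\dots,\alpha_J$ be the $1$-forms $x_p\,dx_q-x_q\,dx_p$, $p<q$, on $\S^n\subset\R^{n+1}$, and let $\xi_j$ be the dual Killing fields. Then
\begin{equation}\label{eq.killing}
\sum_j\alpha_j^2=\gamma,\qquad \tfrac12\sum_j|d\alpha_j|^2=n(n-1).
\end{equation}

\begin{proposition}\label{gap}
Either $\Lambda(\cc)\le n(n-1)$ or $\Lambda(\cc)=\infty$.
\end{proposition}

\begin{proof}
Let $s>0$ be small. The smallness of $s$ and all constants $C$ below depend only on $n$. We first describe one step, which uses one form $\alpha=\alpha_j$ and its dual $\xi$.

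Suppose that $g\ge f^*\gamma'$, where $\gamma'=\gamma+sb$ and $\|b\|_{C^1}\le C$. Apply Lemma~\ref{graph} with $a=\sqrt s\,f^*\alpha$ and $h(u)=s\tan u$. We have $|a|^2\le2s$ and $h'=s+h^2/s$, so $h^2-\frac12h'|a|^2\ge-s^2$. Hence
\begin{equation}\label{eq.loss}
S(\hat g,\mu)\ge S(g,\mu)-\tfrac s2|d\alpha|^2\circ f-Cs^2 .
\end{equation}
Define $\hat f(x)=\exp(\sqrt s\,u(x)\xi)f(x)$. This map is homotopic to $f$ and lies within distance $2\sqrt s$ of it.

For $v\in T_xM$ put $p=df(v)$, $t=du(v)/\sqrt s$ and $\hat p=p+st\xi$. Then $d\hat f(v)$ is the image of $\hat p$ under the rotation $\exp(\sqrt s\,u(x)\xi)$. Moreover $\hat g(v,v)\ge\gamma'(p,p)+s(\alpha(p)+t)^2$, where
\begin{align*}
\gamma'(p,p)&\ge\gamma'(\hat p,\hat p)-2st\,\alpha(\hat p)-2s^2t\,b(\hat p,\xi),\\
s(\alpha(p)+t)^2&=s\big(\alpha(\hat p)+(1-s|\xi|^2)t\big)^2 .
\end{align*}
In the sum the terms $\pm2st\,\alpha(\hat p)$ cancel, and we get
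\begin{align*}
\hat g(v,v)&\ge(\gamma'+s\alpha^2)(\hat p,\hat p)+\tfrac s4t^2-Cs^2|t||\hat p|\\
&\ge(\gamma'+s\alpha^2)(\hat p,\hat p)-Cs^3|\hat p|^2 .
\end{align*}
The rotation preserves $\gamma$ and $\alpha$ and changes $b$ by at most $C\sqrt s$. Thus
\begin{equation}\label{eq.gain}
\hat g\ge\hat f^*(\gamma'+s\alpha^2-Cs^{3/2}\gamma).
\end{equation}

Now start with any $g\ge f^*\gamma$, $f\in\cc$, and a measure with $S(g,\mu)=\lambda(g)$. Perform this step for $j=1,\dots,J$ in turn. All intermediate maps stay within $C\sqrt s$ of $f$. By \eqref{eq.killing}, \eqref{eq.loss} and \eqref{eq.gain}, the final metric $g_J$ and map $f_J\in\cc$ satisfy
\[
g_J\ge(1+s-Cs^{3/2})f_J^*\gamma,\qquad \lambda(g_J)\ge\lambda(g)-n(n-1)s-Cs^{3/2}.
\]
Rescale $g_J$ and take the supremum over $(g,f)$. If $\Lambda=\Lambda(\cc)$ is finite, this gives
\[
\Lambda\ge(1+s-Cs^{3/2})(\Lambda-n(n-1)s-Cs^{3/2})
\]
for all small $s$. Comparing the terms of order $s$ yields $\Lambda\le n(n-1)$.
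\end{proof}

\begin{proposition}\label{equality}
If $\Lambda(\cc)\le n(n-1)$, then $\cc$ is rigid.
\end{proposition}

\begin{proof}
Let $\scal_g\ge n(n-1)$ and $g\ge f^*\gamma$ with $f\in\cc$. Then $\lambda(g)=\Lambda(\cc)=n(n-1)$, so $\scal_g$ and the first eigenfunction are constant. The derivative of $\lambda$ at $g$ in a direction $k$ is therefore $-\vol(M)^{-1}\int\langle\Ric,k\rangle$. It is nonpositive along every path $g_s$, $s\ge0$, with $g_s\ge f_s^*\gamma$ and $f_s\in\cc$.

Taking $k\ge0$ shows $\Ric\ge0$. Taking $k=f^*\gamma-g$ then shows $\langle\Ric,g-f^*\gamma\rangle=0$ pointwise. Thus $\Ric$ vanishes on $\ker df$, and
\begin{equation}\label{eq.ric}
\langle\Ric,f^*\gamma\rangle=n(n-1).
\end{equation}

Choose functions $v_j$ such that $\beta_j=f^*\alpha_j+dv_j$ is coclosed. Put $f_s=\exp(s\sum v_j\xi_j)f$ and $g_s=g-f^*\gamma+f_s^*\gamma$. This path is admissible for both signs of $s$, so $\int\sum_j\Ric(dv_j,f^*\alpha_j)=0$. Together with \eqref{eq.killing}, \eqref{eq.ric} and Bochner's formula for coclosed $1$-forms, this gives
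\begin{align*}
\int_M\Big(n(n-1)+\sum_j\Ric(dv_j,dv_j)\Big)&=\int_M\sum_j\Ric(\beta_j,\beta_j)\\
&=\int_M\sum_j\Big(\tfrac12|f^*d\alpha_j|^2-|\nabla^{\mathrm{sym}}\beta_j|^2\Big).
\end{align*}
Here $\frac12\sum_j|f^*d\alpha_j|^2=2|\wedge^2df|^2\le n(n-1)$, with equality only if $df$ has $n$ singular values equal to $1$. We conclude that $f$ is a Riemannian submersion, that the $\beta_j$ are Killing forms, and that $\Ric(dv_j)=0$.

Killing forms satisfy $\delta d\beta=2\Ric(\beta)$. Writing $f_p=x_p\circ f$, we find
\begin{align*}
\Ric(f_p\,df_q-f_q\,df_p)&=\delta(df_p\wedge df_q)\\
&=(\Delta f_q)\,df_p-(\Delta f_p)\,df_q-[\nabla f_p,\nabla f_q]^\flat
\end{align*}
for any orthonormal coordinates on $\R^{n+1}$. Fix $x\in M$, choose the coordinates so that $f(x)=e_{n+1}$, and let $p<q\le n$. The left side vanishes at $x$. The bracket projects to $[\nabla x_p,\nabla x_q]$, which vanishes at $e_{n+1}$. Taking horizontal parts gives $\Delta f_p(x)=\Delta f_q(x)=0$. Hence $f$ is a harmonic map.

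The Bochner formula for harmonic maps and \eqref{eq.ric} now yield
\[
0=\tfrac12\Delta|df|^2=|\nabla df|^2+\langle\Ric,f^*\gamma\rangle-n(n-1)=|\nabla df|^2 .
\]
So the horizontal and vertical distributions are parallel. As $S^n$ is simply connected, $f$ is the projection of a Riemannian product $\S^n\times F$. The fiber is Ricci-flat because $\Ric$ vanishes on $\ker df$.
\end{proof}

It remains to produce a manifold over the torus when $\Lambda(\cc)=\infty$. We use repeated doubling. The proof of the next lemma combines Gromov's $\mu$-bubbles and his smoothing of singular mean convex boundaries \cite{Gr14,Gr23} with the doubling construction of Gromov and Lawson \cite{GL1}.

\begin{lemma}\label{double}
Let $(X,g)$ be closed of dimension $m\ge3$ with $S(g,\mu)\ge\sigma$, and let $x\colon X\to\R$ satisfy $|dx|\le1$. Then there is a compact smooth domain $\Omega\subset\{x<10\}$, containing $\{x\le1\}$ in its interior, with the following property.

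The double $D\Omega$ carries a metric and a measure with $S\ge\sigma-13$. There is a smooth $1$-Lipschitz map $p\colon D\Omega\to(\Omega,g)$ which agrees with the folding map outside an arbitrarily thin collar of $\partial\Omega$ and maps this collar into itself.
\end{lemma}

\begin{proof}
\emph{Step 1: stretching.} Let $R$ be large. In Steps 1 and 2, constants $C$ are independent of $R$. Apply Lemma~\ref{graph} with $a=R\,dx$ and $h(u)=4\tan(u/R)$, and put $U=Rx+u$. Then
\[
\hat g=g+dU^2,\qquad |U-Rx|<2R,\qquad |dU|_g\le W\le CR .
\]
Since $2Rh'=8+h^2/2$, inequality \eqref{eq.graph} gives
\[
S(\hat g,\mu)\ge\sigma-8+\tfrac12h(u)^2+|d\log W|^2_{\hat g}.
\]
Put $\mu'=e^U\mu$. The vector field $\hat\nabla U=Y/W$ has $\hat g$-length at most $1$, and $|\Div_\mu\hat\nabla U|\le|h(u)|+|d\log W|_{\hat g}$. Hence
\[
S(\hat g,\mu')=S(\hat g,\mu)-2\Div_\mu\hat\nabla U-|dU|_{\hat g}^2\ge\sigma-12 .
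\]

\emph{Step 2: a weakly mean convex set.} Let $P$ be the weighted perimeter of $(\hat g,\mu')$. It is the ordinary perimeter of a metric $\tilde g$ conformal to $\hat g$, and the $\tilde g$-mean curvature is a positive multiple of the weighted one. The density of $P$ with respect to the $g$-perimeter $P_g$ lies between $e^U/(CR)$ and $Ce^U$.

Fix regular values $1<t_1<2<t_2<3$ and $8<t_3<9<t_4<10$ of $x$, and put $E_i=\{x\le t_i\}$. Let $k>0$ be a smooth function which equals $1$ outside $E_2$. Let $E$ minimize $P(E)-\int_Ek\,dV_g$ among subsets of $E_4$ of finite perimeter.

If $V$ extends the outer unit normal of $E_1$ with $|V|_{\tilde g}\le1$, then
\[
P(E\cup E_1)-P(E)\le\int_{E_1\setminus E}\Div_{\tilde g}V\,dV_{\tilde g}.
\]
So we can ensure $E\supset E_1$ by taking $k$ large on $E_1$. For any such $k$, comparison with $E_2$ gives $P(E)\le P(E_2)+\vol_g(X)\le Ce^{5R}$.

We claim that $E$ stays away from $\{x=t_4\}$. On $\{x>t_3\}$ we have $U>6R$, so the $g$-perimeter of $E$ in this set is at most $CRe^{-R}$. Let $K$ be the union of those components of $\{x>t_3\}$ which meet $\{x>t_4\}$. Since $E$ misses $\{x>t_4\}$, the Poincar\'e inequality on $K$ gives
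\begin{equation}\label{eq.small}
\vol_g(E\cap K)\le CRe^{-R}.
\end{equation}
Let $B_r$, $r\le1/R$, be the $g$-balls about a point of $\{x=t_4\}$. They lie in $K$, and $U$ varies by at most $C$ on them. Put $v(r)=\vol_g(E\cap B_r)$. Comparison with $E\setminus B_r$ yields $P_g(E;B_r)\le CR(v'+v)$ for almost all $r$. By the isoperimetric inequality, $v^{(m-1)/m}\le CR(v'+v)$.

The term $CRv$ can be absorbed by \eqref{eq.small}, so $(v^{1/m})'\ge1/(CR)$ wherever $v>0$. If $v(1/2R)$ were positive, we would get $v(1/R)\ge(CR^2)^{-m}$. This contradicts \eqref{eq.small} for large $R$ and proves the claim.

Fix such an $R$. Then $E$ is an unconstrained local minimizer. We take it to be closed, with $\partial E$ the support of its perimeter measure. At regular points, $\partial E$ has outward $\tilde g$-mean curvature at least some $\eta>0$. A point of $\partial E$ which is touched by a ball has a tangent cone lying in a half-space, and is therefore regular; see \cite{Ma} for the regularity theory.

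\emph{Step 3: smoothing.} We work with $\tilde g$. For small $r>0$ let $E'$ be the set of points of $E$ at distance at least $r$ from $\partial E$. It contains $\{x\le1\}$ in its interior.

Let $y\in\partial E'$ and let $z\in\partial E$ be a nearest point, which is regular. Near $z$, bend $\partial E$ outwards by a small positive definite quadratic term. The resulting hypersurface meets $E$ only in $z$, has mean curvature greater than $\eta/2$, and has no focal point on the segment from $z$ to $y$. Its parallel hypersurface through $y$ is thus smooth near $y$. By the Riccati equation it has positive mean curvature, provided $r$ is small in terms of $\eta$ and $\Ric_{\tilde g}$. Its outward signed distance function $\rho$ is negative on $E'\setminus\{y\}$ near $y$.

Call a function \emph{good} where its Hessian has positive trace on every tangent hyperplane. For large $L$, the function $e^{L\rho}-1$ is good on a small closed ball $D_y$ about $y$, which we take disjoint from $\{x\le1\}$. Adding a small constant, we obtain a good function $\psi_y$ on $D_y$ with $\psi_y(y)>0$ and $\psi_y<0$ on $E'\cap\partial D_y$. Finitely many of the sets $\{\psi_y>0\}$ cover $\partial E'$.

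Let $\zeta$ be smooth and convex, with $\zeta=0$ on $(-\infty,0]$ and $\zeta'>0$ on $(0,\infty)$. Extend the finitely many functions $\zeta\circ\psi_y$ to $E'$ by zero and let $\Psi$ be their sum. Then $\Psi$ is smooth, positive on $\partial E'$, and good wherever it is positive. For a small regular value $t>0$, the set $\Omega=\{\Psi\le t\}$ is a smooth compact domain with strictly mean convex boundary.

\emph{Step 4: doubling.} Near $\partial\Omega$ write $\hat g=dt^2+g_t$ and $\mu'=dt\,\mu_t$, where $t\ge0$ is the distance to the boundary. Then $\mathcal H=\partial_t\log\mu_t$ is negative for small $t$, and
\[
S(\hat g,\mu')=S(g_t,\mu_t)-2\partial_t\mathcal H-\mathcal H^2-\tfrac14|\partial_tg_t|^2 .
\]
Fix a smooth even function $\chi_1$ with $\chi_1(t)=|t|$ for $|t|\ge1$ and $\chi_1''>0$ on $(-1,1)$. Put $\chi(t)=\delta\chi_1(t/\delta)$. On the doubled collar use $dt^2+g_{\chi(t)}$ and $dt\,\mu_{\chi(t)}$. By the same formula, the new weighted scalar curvature is at least
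\[
\sigma-12+c\chi''-C(1-\chi'^2),
\]
with $c,C>0$ independent of $\delta$. Where $C(1-\chi'^2)\ge1$, the value $t/\delta$ lies in a fixed compact subset of $(-1,1)$, so $c\chi''\ge C$ for small $\delta$. Hence $S\ge\sigma-13$. Finally, $p(t,y)=(\chi(t),y)$ is $1$-Lipschitz with respect to $\hat g\ge g$.
\end{proof}

\begin{proposition}\label{torus}
If $\Lambda(\cc)=\infty$, then $\deg(\cc)$ is psc.
\end{proposition}

\begin{proof}
Put $\varrho=10\sqrt n$. After scaling, there are $f\in\cc$, $g\ge\varrho^2f^*\gamma$ and $\mu$ with $S(g,\mu)>13n$. We may assume that $e_{n+1}$ is a regular value of $f$, with fiber $F$. The functions $y_i=\varrho f_i$ satisfy $|dy_i|\le1$.

Put $X_0=M$. For $i=1,\dots,n$, apply Lemma~\ref{double} to $X_{i-1}$ and $x=(y_i^2+\frac12)^{1/2}$, and put $X_i=D\Omega$. Pull back all previously defined functions along $p$. As the boundary of $\Omega\times[0,1]$, the manifold $X_i$ has a $B$-structure which restricts to the given one on the first copy of $\Omega$.

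Fix a smooth map $\kappa\colon\R\to\R/\Z$ with $\kappa(t)=t$ near $0$, $\kappa^{-1}(0)=\{0\}$, and $\kappa(t)=\frac12$ for $|t|\ge\frac12$. Define $\theta_i\colon X_i\to\R/\Z$ as $\kappa\circ y_i$ on the first copy of $\Omega$ and as $\frac12$ on the second. This is smooth since $|y_i|>\frac12$ on the collar. Put
\[
Z_i=\{\theta_1=\dots=\theta_i=0,\ y_{i+1}=\dots=y_n=0\}\subset X_i .
\]
The map $p$ identifies a neighborhood of $Z_i$ with a neighborhood of $Z_{i-1}$, compatibly with the defining functions and the $B$-structures. Note that $Z_0=f^{-1}(\pm e_{n+1})$.

On $X_n$ we have $S>0$ and $\sum_{i\le n}y_i^2<100n=\varrho^2$. So $f_{n+1}$ has no zero on $X_n$. Let $X$ be the union of the components on which it is positive. Then $X$ admits positive scalar curvature, and $(\theta_1,\dots,\theta_n)\colon X\to T^n$ has the regular fiber $F$ over $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
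Let $\cc$ be the class of $f$. Proposition~\ref{torus} shows that $\Lambda(\cc)$ is finite. By Proposition~\ref{gap} it is at most $n(n-1)$, and Proposition~\ref{equality} applies.
\end{proof}

\section{Proof of Theorem~\ref{flexible}}

We call a map $f\colon(X,g)\to(N,g_N)$ \emph{contracting} if $g>f^*g_N$. The first lemma is the surgery construction of Gromov and Lawson \cite{GL2}, with a map carried along.

\begin{lemma}\label{surgery}
Let $(X,g)$ be closed with $\scal_g>\sigma$ and let $f\colon X\to N$ be contracting. Let $Q\subset X$ be a closed submanifold with trivialized normal bundle of rank $q\ge3$. Suppose that $Q=\partial V$ with $V$ compact, and that $\bar f\colon V\to N$ extends $f|_Q$.

Then $X'=(X\setminus Q\times D^q)\cup(V\times S^{q-1})$ has a metric with $\scal>\sigma$ and a contracting map to $N$ in the homotopy class determined by $f$ and $\bar f$. Metric and map are unchanged outside an arbitrarily small neighborhood of $Q$, and the volume increases by an arbitrarily small amount.
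\end{lemma}

\begin{proof}
Write $g=dr^2+g_r$ near $Q$. As $r\to0$ we have $r^2\scal_{g_r}\to(q-1)(q-2)$, and the mean curvature of the level sets satisfies $rH_r\to q-1$. For a function $r(s)$ with $0\le\dot r\le1$ put $b=1-\dot r^2$. The metric $ds^2+g_{r(s)}$ has scalar curvature
\[
(1-b)\,\scal_g+b\,\scal_{g_r}-2\ddot rH_r .
\]
If $r\le r_1$ with $r_1$ small and $0\le\ddot r\le\frac b{8r}+\eta r$, this is at least $\min\scal_g-4(q-1)\eta$. It exceeds $\sigma$ for small $\eta>0$.

Let $\zeta$ be a nonincreasing cutoff function which is $1$ near $0$ and $0$ near $r_1$. Solve $\dot r^2=1-(r_*/r)^{1/5}\zeta(r)$, going inwards from $r_1$. For small $r_*$ the bound on $\ddot r$ holds. After a length $O(r_1)$ the solution reaches $r=r_*$, where $\dot r=0$ and $\ddot r=1/(10r_*)$. There we cut off $\ddot r$, so that $r$ becomes a constant $r_0$ close to $r_*$. The map $(s,y)\mapsto f(r(s),y)$ is contracting because $\dot r\le1$.

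Next attach a cylinder $[0,1]\times Q\times S^{q-1}$. On it, interpolate linearly between $g_{r_0}$ and $g|_Q+r_0^2g_{\S^{q-1}}$, and between the maps $f(r_0,\cdot)$ and $f|_Q$ through the maps $f(\tau r_0,\cdot)$. We use a fixed interpolation parameter $\tau$ which is constant near both ends. After rescaling by $r_0^{-2}$, the metric converges locally smoothly to the product of $\S^{q-1}$ and a flat factor as $r_0\to0$. So its scalar curvature tends to infinity. The Lipschitz constant of the map is at most $1+O(r_0)$ times that of $f$.

Finally, make $\bar f$ constant in the collar direction near $Q$. Fix a metric on $V$ for which $\bar f$ is contracting and which equals $dt^2+g|_Q$ near $Q$. Attach the product of $V$ with the sphere of radius $r_0$. For small $r_0$ all pieces have $\scal>\sigma$. The last two have volume $O(r_0^{q-1})$, and the volume of the first tends to $0$ with $r_1$.
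\end{proof}

\begin{lemma}\label{onto}
Let $N$ be a closed connected Riemannian $n$-manifold. If $M$ has a metric with $\scal>\sigma$ and a contracting map $f\colon M\to N$, then it has another metric with $\scal>\sigma$ and a surjective contracting map homotopic to $f$. If $m=n$, the volume increases by at most $2\vol(N)+\eps$, for any prescribed $\eps>0$.
\end{lemma}

\begin{proof}
The ellipsoid $\Sigma=\{|y|^2+\eta^{-2}z^2=1\}\subset\R^m\times\R$ has positive curvature. As $\eta\to0$, its volume tends to $2\omega_m$, twice the volume of the unit ball. Fix a small $\eta$.

For all sufficiently small $\rho$, the copy of $\Sigma$ scaled by $(1+\eta)\rho$ has $\scal>\sigma$. For $x\in N$, the map $(y,z)\mapsto\exp_x(\rho y_1,\dots,\rho y_n)$ is contracting on this copy. It is null-homotopic and sends the lower half onto the closed $\rho$-ball about $x$.

Cover $N$ by finitely many such balls with $\sum\omega_n\rho_i^n\le\vol(N)+\eta$. Use Lemma~\ref{surgery} with $V$ an interval to connect the top of each ellipsoid to $M$. This changes neither the manifold $M$ nor the homotopy class. The lower halves are untouched, so the new map is surjective. The volume bound follows by taking $\eta$ small.
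\end{proof}

Let $d$ be psc, as witnessed by $\theta\colon X\to T^n$. Pull back the covering $T^n\to T^n$ given by multiplication with $k$. This yields a Riemannian covering $X_k\to X$ and a map $X_k\to T^n$ with the same fibers as $\theta$ and Lipschitz constant $O(1/k)$. Composing with the collapse map $T^n\to S^n$, we obtain
\begin{equation}\label{eq.covers}
f_k\colon X_k\to\S^n,\qquad \deg(f_k)=d,\qquad \mathrm{Lip}(f_k)\to0,
\end{equation}
with a positive lower bound on $\scal_{X_k}$ which is independent of $k$.

The next lemma uses two known results.
\begin{itemize}[label=$\triangleright$,leftmargin=5mm]
\item In dimensions $3$ to $7$, a compact band with $\scal\ge1$ whose two boundary parts are sufficiently far apart contains a closed separating hypersurface admitting positive scalar curvature \cite{Gr23,CRZ}. The hypersurface bounds a $\mu$-bubble, so it is two-sided, and orientability is not used in the proof.
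\item A complete connected manifold of dimension $m\ge4$ with $\scal\ge1$ has a continuous map to a simplicial complex of dimension at most $m-2$ whose fibers have diameter at most $C(m)$ \cite{O1}. We need this only for $m\ge8$.
\end{itemize}

\begin{lemma}\label{low}
Let $d=\deg(\cc)$ be psc. If $m\le7$, then $d$ is represented by a possibly empty manifold of positive scalar curvature. If $m\le n+1$, then $\cc$ is the trivial class.
\end{lemma}

\begin{proof}
Let $m\le7$ and let $\theta\colon X\to T^n$ be a witness. The infinite cyclic covering of $X$ defined by $\theta_1$ contains arbitrarily wide compact bands. It therefore contains a separating hypersurface admitting positive scalar curvature. This hypersurface is bordant inside the covering to a regular level set of $\theta_1$, so its map $(\theta_2,\dots,\theta_n)$ to $T^{n-1}$ has degree $d$.

We repeat this. If $m-n\ge2$, we reach the required representative after $n$ steps. If $m-n\le1$, we reach a union of spheres and projective planes with a map of degree $d$ to $T^1$ or $T^2$. This map is null-homotopic, so $d=0$.

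Now let $8\le m\le n+1$. For large $k$, the map $f_k$ in \eqref{eq.covers} is almost constant on the fibers of a map from $X_k$ to an $(m-2)$-complex. By interpolation on a fine subdivision, $f_k$ factors through this complex up to homotopy. Since $m-2<n$, it is null-homotopic, and again $d=0$.

Finally, if $m\le n+1$, then $m\le2n-2$. In this stable range the Pontryagin--Thom construction identifies $[M,S^n]$ with the bordism group in dimension $m-n$ defined by $M\to BO$. This group is $\Omega_{m-n}(B)$, because $M\to B$ is $2$-connected and $m-n\le1$. Hence $d=0$ implies that $\cc$ is trivial.
\end{proof}

We also need the standard bordism theorem \cite{GL2,Kr,EF}. Let $B'\to BO$ be a fibration and let $M'$ be a closed $B'$-manifold of dimension at least $5$ whose structure map $M'\to B'$ is $2$-connected. Then $M'$, with its $B'$-structure, arises from any nonempty $B'$-bordant manifold by $B'$-surgeries of codimension at least $3$.

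\begin{proof}[Proof of Theorem~\ref{flexible}]
(a) By Lemma~\ref{onto} and scaling, it suffices to find for each $\sigma$ a metric with $\scal>\sigma$ and a contracting map in $\cc$. If $m\le4$, then $m\le n+1$, so $\cc$ is trivial by Lemma~\ref{low} and a constant map will do.

Let $m\ge5$ and $f\in\cc$. Forgetting the map to $S^n$ and taking its degree gives an isomorphism $\Omega_m(B\times S^n)\cong\Omega_m(B)\oplus\Omega_{m-n}(B)$. With $f_k$ as in \eqref{eq.covers}, it follows that
\[
[M,f]=[M,\mathrm{const}]+[X_k,f_k]-[X_k,\mathrm{const}].
\]
Scale $M$ and $X$ so that $\scal>\sigma$, and then choose $k$ so large that $f_k$ is contracting. The map $M\to B\times S^n$ is $2$-connected because $n\ge3$. So $(M,f)$ arises from the right-hand side by surgeries of codimension at least $3$, and the map to $S^n$ extends over their traces. Apply Lemma~\ref{surgery} to each of them.

(b) Let $F\subset M$ be a framed regular fiber of a map in $\cc$. Give $M$ a metric with $\scal>\sigma$ and a constant map to $S^n$. Give $F\times S^n$ the product of a large metric on $F$ and a round metric of radius slightly greater than $1$. Then $\scal>\sigma$ on $F\times S^n$, and the projection to $\S^n$ is contracting.

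Apply Lemma~\ref{surgery} to the disjoint union, with $Q=F\sqcup(F\times\{\mathrm{pt}\})$ and $V=F\times[0,1]$. The resulting manifold is $M$. The resulting map is homotopic to the Pontryagin--Thom collapse of $F$, which lies in $\cc$.
\end{proof}

\section{Proof of the corollary and of Theorem~\ref{volume}}

\begin{proof}[Proof of the corollary]
A class cannot be both rigid and flexible. By Theorems~\ref{rigid} and~\ref{flexible}, $\cc$ is flexible if its degree is psc, and rigid otherwise. Part (a) now follows from Lemma~\ref{low}.

(b) If $F\times T^n$ admits positive scalar curvature, then $[F]$ is psc. Conversely, let $\theta\colon X\to T^n$ witness that $[F]$ is psc. Let $\pi_i$ be the endomorphism of $\Omega_m(B\times T^n)$ which makes the $i$-th coordinate constant. By the suspension isomorphism, $1-\pi_i$ replaces a manifold by the product of a circle and a regular level set of its $i$-th coordinate. Hence
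\[
[F\times T^n]=(1-\pi_1)\cdots(1-\pi_n)[X,\theta].
\]
The right side is represented by a disjoint union of copies of $X$. As $f$ is a fiber bundle over a $2$-connected base, the inclusion $F\to M$ is $2$-connected, and so is $F\times T^n\to B\times T^n$. By the bordism theorem and Lemma~\ref{surgery}, $F\times T^n$ admits positive scalar curvature.

(c) If $M$ is not spin, then $B=BSO$. Every oriented bordism class of positive dimension is represented by a manifold of positive scalar curvature \cite{GL2}, so $[F]$ is psc. If $M$ is spin, then $B=B\mathrm{Spin}$, and every class with $\alpha=0$ has such a representative \cite{St}.

Conversely, let $\theta\colon X\to T^n$ be a spin witness for $[F]$. The Rosenberg index of $X$ in $KO_m(C^*\Z^n)\cong KO_m(T^n)$ vanishes \cite{Ro}. Its component on the top cell is $\alpha(F)$, so $\alpha(F)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
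(a) Scale a metric of positive scalar curvature on $M$ until $\scal>S_0$ and the volume is as small as needed. Then apply Lemma~\ref{onto} to a constant map.

(b) Let $f\colon M\to\S^n$ be surjective and $1$-Lipschitz, and suppose that $f$ is null-homotopic. Then every regular value has a positive even number of preimages. The area formula gives
\[
2\vol(\S^n)\le\int_M|\det df|\le\vol(M)\le2\vol(\S^n).
\]
So $|\det df|=1$ everywhere and $f$ is a covering of $S^n$. Thus $f$ is a diffeomorphism, a contradiction. Hence $f$ is not null-homotopic, and it is an isometry by part (a) of the corollary.
\end{proof}

\end{document}
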